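# Reflexivity and factorization for subnormal algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** A classical theorem of Olin and Thomson says that every subnormal operator is reflexive. We prove that every subnormal tuple is reflexive. More generally, if a unital algebra of operators has a commuting normal extension, then an operator that preserves all of its invariant subspaces belongs to its weak-$*$ closure. This closure also has the factorization property $(\mathbb A_1(1))$. No hypothesis is made on the spectrum, the multiplicity or the number of generators. The main step turns an approximate realization of a linear functional on a cyclic subspace into an exact one.

## 1. Introduction

### 1.1. Reflexivity theorems and the main result

Let $S$ be the shift on the Hardy space $H^2$. Sarason [Sa] showed that an operator which preserves every invariant subspace of $S$ is a weak limit of polynomials in $S$. An operator with this property is called *reflexive*. Sarason also treated normal operators. After Scott Brown [Br] found invariant subspaces for subnormal operators, Olin and Thomson [OT] proved that all subnormal operators are reflexive. They also showed that each weak-$*$ continuous functional on the algebra generated by such an operator is a vector functional. Bercovici and Conway [BC] obtained the optimal norm estimate for the two vectors.

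The proof of Olin and Thomson depends on the structure of weak-$*$ closures of polynomials in the plane, which has no known counterpart in several variables. Subnormal tuples do have invariant subspaces [Ya]; see also [Th, Tr]. Their reflexivity has been established for particular classes:

- commuting isometries, by Bercovici [Be], and jointly quasinormal families, by Azoff and Ptak [AP];
- tuples with dominating spectrum, or with an isometric $H^\infty$ calculus, over the ball, by Eschmeier [E1], with extensions to strictly pseudoconvex and bounded symmetric domains by Didas and Eschmeier [DE];
- spherical isometries, by Didas [Di], and more general multivariable isometries, by Eschmeier [E2].

See also McCarthy [Mc], and Prunaru [Pr] for factorization in multiplier algebras of reproducing kernel subspaces of $L^2$. The question behind this work is whether *every* subnormal tuple is reflexive. To our knowledge it has remained open. Our main result answers it affirmatively.

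### 1.2. Definitions and the main theorem

Hilbert spaces are complex and need not be separable. Inner products are linear in the first variable, and invariant subspaces are closed.

A unital subalgebra $\mathcal S\subseteq\mathcal B(H)$ is a *subnormal algebra* if there are a Hilbert space $K\supseteq H$ and a commuting family of normal operators on $K$, leaving $H$ invariant, whose restrictions to $H$ generate $\mathcal S$. A tuple is *subnormal* if the unital algebra that it generates is. We write $\operatorname{Alg}\operatorname{Lat}\mathcal S$ for the set of bounded operators that preserve every invariant subspace of $\mathcal S$.

**Theorem 1.1.** *If $\mathcal S\subseteq\mathcal B(H)$ is a subnormal algebra and $T\in\mathcal B(H)$, then the following are equivalent.*

1. *$T\in\operatorname{Alg}\operatorname{Lat}\mathcal S$;*
2. *$T$ lies in the closure of $\mathcal S$ in the weak operator topology;*
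3. *$T$ lies in the weak-$*$ closure of $\mathcal S$.*

*In particular, every subnormal tuple is reflexive.*

The proof uses the following factorization theorem, whose conclusion is known as property $(\mathbb A_1(1))$.

**Theorem 1.2.** *Let $\mathcal W$ be the weak-$*$ closure of a subnormal algebra on $H$. For every weak-$*$ continuous functional $\Lambda$ on $\mathcal W$ and every $\varepsilon>0$, there are $f,g\in H$ such that*
$$\Lambda(W)=\langle Wf,g\rangle\quad(W\in\mathcal W),\qquad \|f\|\,\|g\|\le(1+\varepsilon)\|\Lambda\|.$$

### 1.3. Approximate and exact realizations

The plan of the proof resembles one in a paper of Luo, McCullough and Tsikalas [LMT, Section 6 and Appendix C] on Beurling-type theorems. There, a positivity condition known on invariant subspaces is extended to all tuples satisfying a von Neumann inequality. The condition is first transferred to semi-invariant subspaces. An abstract tuple, after a small perturbation, is then realized *exactly* on such a subspace, and the perturbation is removed in the limit. Exactness is obtained from an approximation by letting a positive term, held in reserve, absorb the error, and by iterating.

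We consider the commutator of $T\in\operatorname{Alg}\operatorname{Lat}\mathcal S$ with an element $a$ of the algebra. The commutator has zero compression to certain semi-invariant subspaces on which $a$ acts as a scalar $\lambda$ (Lemma 5.2). Our abstract objects are functionals that annihilate the multiples of $a-\lambda$. We realize them exactly on these subspaces, after a small perturbation of the cyclic vector (Theorem 4.1), and then pass to the limit.

In [LMT] the approximation comes from Voiculescu's theorem, which needs infinite multiplicity, and the reserve comes from the Poisson kernel, which needs a circle action. Neither is available here, so no theorem of [LMT] is used. Our approximation is a truncation, our reserve is a penalty term, and the iteration is carried out by Ekeland's variational principle in a degenerate metric.

Several older ideas also enter. The use of vector functionals to produce invariant subspaces is due to Brown [Br]. Cauchy transforms of annihilating measures were used for this purpose by Brennan [Bn]. Factoring a functional through an extremal function in $L^q$, $q>2$, is Thomson's device [Th]; see also [Tr]. We combine it with a random choice of the cyclic vector and with large even exponents.

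### 1.4. Organization

Section 2 fixes a function model. Section 3 proves Theorem 1.2, and Section 4 proves the exact realization theorem. Section 5 shows that $\operatorname{Alg}\operatorname{Lat}\mathcal S$ commutes with $\mathcal S$. Section 6 completes the proof of Theorem 1.1 and gives two consequences. Examples and questions occupy Sections 7 and 8.

## 2. Preliminaries

### 2.1. The function model

By Fuglede's theorem and the spectral theorem, a commuting family of normal operators is unitarily equivalent to a family of multiplication operators on a scalar $L^2$ space. Thus the following assumption involves no loss of generality.

**Assumption 2.1.** $(X,\mu)$ is a measure space, $A$ is a unital subalgebra of $L^\infty(\mu)$, and $H$ is an $A$-invariant subspace of $L^2(\mu)$. The algebra $\mathcal S$ consists of the multiplication operators $M_a|_H$, $a\in A$.

We do not require $A$ to generate $L^\infty(\mu)$. Nor do we require $\mu$ to be $\sigma$-finite: countably many functions in $L^2(\mu)$ always vanish off a common $\sigma$-finite set.

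For a finite measure $\nu\ll\mu$ and $1\le q<\infty$, let $P^q(\nu)$ be the closure of $A$ in $L^q(\nu)$. For $f\in H$, set
$$[f]=\overline{Af},\qquad d\nu_f=|f|^2\,d\mu .$$
The map $y\mapsto yf$ is a unitary from $P^2(\nu_f)$ onto $[f]$ that commutes with multiplication by $A$.

### 2.2. Standard tools

The weak-$*$ continuous functionals on $\mathcal B(H)$ are those of the form $W\mapsto\sum_j\langle Wf_j,g_j\rangle$, with $(f_j)$ and $(g_j)$ square-summable. A weak-$*$ continuous functional of norm less than $c$ on a weak-$*$ closed subspace has such a representation with
$$\Big(\sum\|f_j\|^2\Big)^{1/2}\Big(\sum\|g_j\|^2\Big)^{1/2}<c.$$

**Theorem 2.2** (Ekeland [Ek]). *Let $(Y,d)$ be a complete metric space and let $J:Y\to\mathbb R$ be continuous and bounded below. Given $x_0\in Y$ and $\varepsilon>0$, there is $x\in Y$ such that $J(x)\le J(x_0)$ and*
$$J(x')\ge J(x)-\varepsilon\, d(x',x)\qquad(x'\in Y).$$

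We write $d\lambda$ for area measure on $\mathbb C$. The Cauchy–Green formula gives
$$\int_{|\lambda|<R}\frac{d\lambda}{z-\lambda}=\pi\bar z\qquad(|z|<R),\tag{2.1}$$
and the integral of the modulus of the integrand is at most $4\pi R$.

## 3. Factorization of functionals

This section proves Theorem 1.2 in the following quantitative form. Here $\Gamma$ is Euler's function.

**Theorem 3.1.** *Let $f_j\in H$ and $g_j\in L^2(\mu)$ be square-summable sequences, and put $F=(\sum|f_j|^2)^{1/2}$ and $G=(\sum|g_j|^2)^{1/2}$. Let $n\ge2$ be an integer and $p=2n/(2n-1)$. There are $f,g\in H$ such that*
$$\sum_j\langle af_j,g_j\rangle=\langle af,g\rangle\quad(a\in A),\qquad \|f\|\,\|g\|\le\Gamma(2-p)^{1/p}\|F\|_2\|G\|_2 .$$

The proof needs two lemmas. In both, $q=2n$ is the exponent conjugate to $p$.

**Lemma 3.2.** *There are $u\in H$ and $C\ge0$ such that*
$$\Big|\sum_j\langle af_j,g_j\rangle\Big|\le C\|a\|_{L^q(\nu_u)}\quad(a\in A),\qquad C\|u\|^{1/n}\le\Gamma(2-p)^{1/p}\|F\|_2\|G\|_2 .$$

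*Proof.* Put $h=\sum f_j\bar g_j$. Then $|h|\le FG$, and the functional is $a\mapsto\int ah\,d\mu$. We may assume that $F\ne0$. The set $X_0=\{F>0\}$ is $\sigma$-finite.

Let $\gamma_j$ be independent complex Gaussian variables with mean $0$ and $\mathbb E|\gamma_j|^2=1$. The series $u=\sum\gamma_jf_j$ converges in mean square to a random vector of $H$, and $\mathbb E\|u\|^2=\|F\|_2^2$. For almost every $s\in X_0$, the variable $u(s)$ has the distribution of $F(s)\gamma_1$. In particular, almost surely $u\ne0$ almost everywhere on $X_0$. Set
$$I=\int_{X_0}|h|^p|u|^{2-2p}\,d\mu .$$
Since $|\gamma_1|^2$ is exponentially distributed and $p<2$, we have $\mathbb E|\gamma_1|^{2-2p}=\Gamma(2-p)$. By the theorems of Tonelli and Hölder,
$$\mathbb E I\le\Gamma(2-p)\int F^{2-p}G^p\,d\mu\le\Gamma(2-p)\|F\|_2^{2-p}\|G\|_2^p .$$
Since $2/q+(2-p)/p=1$, another application of Hölder's inequality gives
$$\mathbb E\big(\|u\|^{2/q}I^{1/p}\big)\le\big(\mathbb E\|u\|^2\big)^{1/q}(\mathbb EI)^{1/p}\le\Gamma(2-p)^{1/p}\|F\|_2\|G\|_2 .$$

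Fix an outcome for which $u\neq0$ almost everywhere on $X_0$, $I$ is finite, and $\|u\|^{2/q}I^{1/p}$ does not exceed this bound. As $2p/q=2p-2$,
$$\Big|\int ah\,d\mu\Big|\le\int_{X_0}|a||u|^{2/q}\cdot|h||u|^{-2/q}\,d\mu\le\|a\|_{L^q(\nu_u)}I^{1/p}.$$
Take $C=I^{1/p}$. ∎

**Lemma 3.3.** *Let $u\in H$, and let $\Lambda$ be a linear functional on $A$ with $|\Lambda(a)|\le C\|a\|_{L^q(\nu_u)}$. There are $f,g\in[u]$ with $\Lambda(a)=\langle af,g\rangle$ for $a\in A$ and $\|f\|\,\|g\|\le C\|u\|^{1/n}$.*

*Proof.* Write $\nu=\nu_u$. The functional extends to $P^q(\nu)$ with norm $c\le C$, and we may assume that $c>0$. As $P^q(\nu)$ is a reflexive Banach space, there is $x\in P^q(\nu)$ with $\|x\|_q=1$ and $\Lambda(x)=c$.

By the Hahn–Banach theorem, $\Lambda$ is represented by a function in $L^p(\nu)$ of norm $c$. The case of equality in Hölder's inequality identifies this function as $c|x|^{2n-2}\bar x$. Hence
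$$\Lambda(a)=c\int a\,x^{n-1}\,\bar x^{\,n}\,|u|^2\,d\mu=\langle af,g\rangle,\qquad f=x^{n-1}u,\quad g=c\,x^nu .$$

If $a_i\in A$ and $a_i\to x$ in $L^{2n}(\nu)$, then $a_i^j\to x^j$ in $L^2(\nu)$ for $1\le j\le n$. Thus $f,g\in[u]$. Finally, $\|g\|=c$, and
$$\|f\|^2=\int|x|^{2n-2}\,d\nu\le\nu(X)^{1/n}=\|u\|^{2/n}.\qquad∎$$

*Proof of Theorems 3.1 and 1.2.* The two lemmas give Theorem 3.1. For Theorem 1.2, represent a nonzero $\Lambda$ as in Subsection 2.2, with $c$ slightly larger than $\|\Lambda\|$. Apply Theorem 3.1 with $n$ large, noting that $\Gamma(2-p)^{1/p}\to1$ as $n\to\infty$. The resulting identity extends from $\mathcal S$ to $\mathcal W$ by weak-$*$ continuity. ∎

## 4. An exact realization theorem

Theorem 3.1 gives no control on the position of the vector $f$. In this section we factor a functional on $P^2(\nu)$ through a vector close to the constant function $1$, and we keep track of the second factor. Throughout, $\nu\ll\mu$ is a finite measure and norms are taken with respect to $\nu$.

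For a measurable function $h$ and $M>0$, put
$$h_M=h\,\mathbf 1_{\{|h|\le M\}},\qquad \tau(h,M)=\Big(M^{2/3}\int_{\{|h|>M\}}|h|^{4/3}\,d\nu\Big)^{1/2}.$$

**Theorem 4.1.** *Let $h\in L^{4/3}(\nu)$, $M>0$ and $\tau=\tau(h,M)$. There are $x\in P^2(\nu)$ and $r\in L^2(\nu)$ such that*
$$\int yh\,d\nu=\int y\,x\,(h_M+r)\,d\nu\quad(y\in A),\tag{4.1}$$
$$\|x-1\|_2\le3\tau/M,\qquad\|r\|_2\le18\tau .\tag{4.2}$$

The pair $x=1$, $r=0$ satisfies (4.1) approximately, with error $\int y(h-h_M)\,d\nu$. To remove the error we work in the metric induced by the Mazur map $\Theta(z)=|z|z$. Its useful feature is that a small step $y$ from the point $x$ has length governed by $\|xy\|_2$.

**Lemma 4.2.** *The formula $d(x,x')=\|\Theta(x)-\Theta(x')\|_2$ defines a complete metric on $P^4(\nu)$ that induces the norm topology. Moreover,*
$$\|x-1\|_2\le2d(x,1),\qquad\|x-1\|_4^2\le2d(x,1),\tag{4.3}$$
*and, for $y\in A$ and $t>0$,*
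$$d(x+ty,x)\le t\,\big\|(2|x|+t|y|)\,y\big\|_2 .\tag{4.4}$$

*Proof.* For $z,w\in\mathbb C$ we have
$$\tfrac12(|z|+|w|)|z-w|\le|\Theta(z)-\Theta(w)|\le(|z|+|w|)|z-w|.$$
The upper bound follows from $\Theta(z)-\Theta(w)=|z|(z-w)+(|z|-|w|)w$. The lower bound follows from
$$\operatorname{Re}\big[(\Theta(z)-\Theta(w))\overline{(z-w)}\big]=\tfrac12(|z|+|w|)\big(|z-w|^2+(|z|-|w|)^2\big).$$
These bounds give (4.4), the first inequality of (4.3), and
$$\tfrac12\|x-x'\|_4^2\le d(x,x')\le(\|x\|_4+\|x'\|_4)\|x-x'\|_4 .$$
The remaining assertions follow from the last display. ∎

*Proof of Theorem 4.1.* If $\tau=0$, take $x=1$ and $r=0$. Suppose that $\tau>0$, and put $\eta=\|h-h_M\|_{4/3}$, so that $\tau=M^{1/3}\eta^{2/3}$. For $x\in P^4(\nu)$, set $\rho(x)=d(x,1)$ and
$$J_0(x)=\operatorname{Re}\int\Big[\tfrac12h_M(x-1)^2-(h-h_M)(x-1)\Big]\,d\nu,\qquad J(x)=J_0(x)+3M\rho(x)^2 .$$
The term $3M\rho^2$ is the reserve. By (4.3), the first term of $J_0$ has modulus at most $2M\rho^2$, and the second has modulus at most $\eta(2\rho)^{1/2}$. Therefore
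$$J(x)\ge M\rho(x)^2-\eta\,(2\rho(x))^{1/2}.\tag{4.5}$$
Thus $J$ is bounded below. It is continuous, and $J(1)=0$.

Apply Theorem 2.2 with $x_0=1$ and $\varepsilon=\tau$, and let $x\in P^4(\nu)\subseteq P^2(\nu)$ be the resulting point. Since $J(x)\le0$, inequality (4.5) gives
$$\rho(x)\le2^{1/3}(\eta/M)^{2/3}=2^{1/3}\tau/M .\tag{4.6}$$
Together with (4.3), this proves the first estimate in (4.2).

Now let $y\in A$ and $t>0$, and write $d_t=d(x+ty,x)$. By the triangle inequality,
$$\rho(x+ty)^2-\rho(x)^2\le d_t\,(2\rho(x)+d_t).$$
The inequality $J(x+ty)\ge J(x)-\tau d_t$ therefore implies
$$J_0(x+ty)-J_0(x)\ge-d_t\big(\tau+6M\rho(x)+3Md_t\big).$$
Divide by $t$ and let $t\downarrow0$. The left side tends to $\operatorname{Re}\int y(h_Mx-h)\,d\nu$. By (4.4) and (4.6),
$$\operatorname{Re}\int y(h_Mx-h)\,d\nu\ge-\big(2\tau+12M\rho(x)\big)\|xy\|_2\ge-18\tau\|xy\|_2 .$$
Multiplying $y$ by a unimodular constant, we obtain
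$$\Big|\int y(h-h_Mx)\,d\nu\Big|\le18\tau\|xy\|_2\qquad(y\in A).$$
Hence $xy\mapsto\int y(h-h_Mx)\,d\nu$ is a well-defined functional of norm at most $18\tau$ on the subspace $xA$ of $L^2(\nu)$. It has the form $xy\mapsto\int xy\,r\,d\nu$ for some $r$ with $\|r\|_2\le18\tau$. This is (4.1). ∎

## 5. The commutation property

The main result of this section is the following.

**Theorem 5.1.** *Every $T\in\operatorname{Alg}\operatorname{Lat}\mathcal S$ commutes with $\mathcal S$.*

Fix $f\in H$, and write $\nu=\nu_f$ and $P=P^2(\nu)$. Since $T$ preserves $[f]$, it induces a bounded operator $T_f$ on $P$, determined by $(T_fy)f=T(yf)$. This operator preserves every $A$-invariant subspace of $P$. For $a\in A$, put
$$D_a=T_fM_a-M_aT_f\in\mathcal B(P),\qquad\psi_a=D_a1\in P .$$
Then $\psi_a$ is linear in $a$, and $\psi_af=T(af)-aTf$. We must show that $\psi_a=0$.

The first lemma implies that $D_a$ has zero compression to each semi-invariant subspace $\overline{Ax}\ominus\overline{(a-\lambda)Ax}$.

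**Lemma 5.2.** *Let $x\in P$, $k\in L^2(\nu)$ and $\lambda\in\mathbb C$. If $\int(a-\lambda)y\,xk\,d\nu=0$ for all $y\in A$, then $\int(D_ax)\,k\,d\nu=0$.*

*Proof.* The subspace $Z=\overline{(a-\lambda)Ax}$ is $A$-invariant and is annihilated by $k$. It contains $(a-\lambda)x$, and hence $T_f((a-\lambda)x)$. It also contains $(a-\lambda)T_fx$, because $T_fx\in\overline{Ax}$. The difference of these two vectors is $D_ax$. ∎

**Lemma 5.3.** *For every $a\in A$, the function $\bar a\psi_a$ belongs to $P$.*

*Proof.* Let $m\in L^2(\nu)$ satisfy $\int ym\,d\nu=0$ for all $y\in A$. It suffices to show that $\int\bar a\psi_am\,d\nu=0$. Choose $R>\|a\|_\infty$. For $\lambda\in\mathbb C$, put $h^\lambda=m/(a-\lambda)$. This function is defined $\nu$-almost everywhere for all but countably many $\lambda$.

*Step 1: almost every Cauchy kernel is admissible.* For each $M>0$, Tonelli's theorem gives
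$$\int_{\mathbb C}\tau(h^\lambda,M)^2\,d\lambda=M^{2/3}\int|m|^{4/3}\int_{|\lambda-a|<|m|/M}\frac{d\lambda}{|\lambda-a|^{4/3}}\,d\nu=3\pi\|m\|_2^2 .$$
By Fatou's lemma, applied along the integers $M$, for almost every $\lambda$ there are $K<\infty$ and a sequence $M_j\to\infty$ with
$$\tau(h^\lambda,M_j)\le K\quad\text{for all }j.\tag{5.1}$$
In particular, $h^\lambda\in L^{4/3}(\nu)$. Moreover, $\psi_am\in L^1(\nu)$, so $\psi_ah^\lambda\in L^1(\nu)$ for almost every $\lambda$ with $|\lambda|<R$. Fix $\lambda$ with all these properties, and write $h=h^\lambda$.

*Step 2: exact realization.* Theorem 4.1, applied with $M=M_j$, gives $x_j$ and $r_j$. Set $k_j=h_{M_j}+r_j$. By (4.2) and (5.1), $\|r_j\|_2\le18K$ and
$$\varepsilon_j:=\|x_j-1\|_2\|k_j\|_2\le\frac{3K\,(\|h_{M_j}\|_2+18K)}{M_j}.$$
The functions $h_{M_j}/M_j$ are bounded by $1$ and tend to $0$ pointwise. Hence $\varepsilon_j\to0$.

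For $y\in A$, identity (4.1) gives
$$\int(a-\lambda)y\,x_jk_j\,d\nu=\int(a-\lambda)yh\,d\nu=\int ym\,d\nu=0 .$$
By Lemma 5.2, $\int(D_ax_j)k_j\,d\nu=0$. Consequently,
$$\Big|\int\psi_ak_j\,d\nu\Big|=\Big|\int\big(D_a(1-x_j)\big)k_j\,d\nu\Big|\le\|D_a\|\,\varepsilon_j\longrightarrow0 .\tag{5.2}$$

*Step 3: passage to the limit.* For $y\in A$, identity (4.1) also gives
$$\int yr_j\,d\nu=\int y(1-x_j)k_j\,d\nu+\int y(h-h_{M_j})\,d\nu .$$
Both terms on the right tend to $0$, since $y$ is bounded and $h\in L^1(\nu)$. The sequence $(r_j)$ is bounded in $L^2(\nu)$ and $A$ is dense in $P$. It follows that $\int\psi_ar_j\,d\nu\to0$.

By dominated convergence, $\int\psi_ah_{M_j}\,d\nu\to\int\psi_ah\,d\nu$. Comparing with (5.2), we conclude that
$$\int\frac{\psi_am}{a-\lambda}\,d\nu=0\qquad\text{for almost every }\lambda\text{ with }|\lambda|<R .$$
Integrate over this disk. By Fubini's theorem and (2.1), $\pi\int\bar a\psi_am\,d\nu=0$. ∎

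*Proof of Theorem 5.1.* Let $a,b\in A$ and $t\in\mathbb C$. Applying Lemma 5.3 to $a$, $b$ and $b+ta$ shows that
$$t\,\bar b\psi_a+\bar t\,\bar a\psi_b\in P .$$
The choices $t=1$ and $t=i$ give $\bar b\psi_a\in P$. Thus $\psi_a$ belongs to
$$N=\{u\in P:\ \bar bu\in P\text{ for all }b\in A\}.$$

This is a closed subspace. Since $A$ is an algebra, $N$ is invariant under multiplication by $b$ and by $\bar b$ for every $b\in A$. Hence $N$ reduces each $M_b$ on $L^2(\nu)$, and $P\ominus N$ is $A$-invariant. Both $N$ and $P\ominus N$ are therefore invariant under $T_f$ and $D_a$.

For a Borel set $\Delta\subseteq\mathbb C$, multiplication by $\mathbf 1_\Delta(a)$ is a spectral projection of $M_a$, so it preserves $N$. The subspaces $\mathbf 1_\Delta(a)N$ and $\mathbf 1_{\mathbb C\setminus\Delta}(a)N$ are $A$-invariant and have orthogonal sum $N$. It follows that $T_f|_N$ commutes with the spectral projections of the normal operator $M_a|_N$. Hence $D_a$ vanishes on $N$.

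The range of $D_a$ is thus contained in $P\ominus N$. Since $\psi_a=D_a1$ also lies in $N$, we get $\psi_a=0$. As $f$ was arbitrary, the proof is complete. ∎

## 6. The characterization

We now assemble the preceding results. The first part of the next proposition is Yoshino's argument [Yo]. The passage from factorization to reflexivity that follows it is standard; see [HN].

**Proposition 6.1.** *If $T\in\operatorname{Alg}\operatorname{Lat}\mathcal S$ and $f,g\in H$, then*
$$|Tf|\le\|T\|\,|f|\qquad\text{and}\qquad g\,Tf=f\,Tg\qquad\mu\text{-almost everywhere}.$$

*Proof.* Put $\varphi=T_f1$. By Theorem 5.1, $T_fy=\varphi y$ for $y\in A$. Passing to almost everywhere convergent subsequences extends this identity to all $y\in P^2(\nu_f)$. Thus $\varphi^n=T_f^n1$, and
$$\|\varphi^n\|_{L^2(\nu_f)}\le\|T\|^n\|f\|\qquad(n\ge1).$$
Hence $|\varphi|\le\|T\|$ almost everywhere for $\nu_f$. Since $Tf=\varphi f$, the first assertion follows.

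Apply it to $g$, and to $f+\lambda g$ for $\lambda$ in a countable dense subset of $\mathbb C$. By continuity in $\lambda$, at every point $s$ outside one null set,
$$|Tf(s)+\lambda Tg(s)|\le\|T\|\,|f(s)+\lambda g(s)|\qquad\text{for all }\lambda\in\mathbb C .$$
If $g(s)\ne0$, take $\lambda=-f(s)/g(s)$. If $g(s)=0$, then $Tg(s)=0$. In both cases $g(s)Tf(s)=f(s)Tg(s)$. ∎

*Proof of Theorem 1.1.* The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are immediate. Assume (1). Let $(f_j)$ and $(g_j)$ be square-summable sequences in $H$ such that
$$\sum_j\langle af_j,g_j\rangle=0\qquad(a\in A).$$
By the Hahn–Banach theorem, it suffices to show that $\sum_j\langle Tf_j,g_j\rangle=0$.

Let $H_0$ be the smallest $A$-invariant subspace containing all the $f_j$, and let $X_0=\bigcup_j\{f_j\ne0\}$. Define $\varphi=Tf_j/f_j$ on $\{f_j\neq0\}$, and $\varphi=0$ off $X_0$. By Proposition 6.1, this definition is consistent almost everywhere and $\varphi\in L^\infty(\mu)$.

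If $f\in H_0$, then $f$ and $Tf$ vanish off $X_0$, and $f_j\,Tf=f\,Tf_j$ for every $j$. Hence $Tf=\varphi f$. Since $T$ preserves $H_0$, this subspace is invariant under the algebra $B$ generated by $A$ and $\varphi$.

Apply Theorem 3.1 with $B$ and $H_0$ in place of $A$ and $H$. It gives $f,g\in H_0$ such that
$$\sum_j\langle bf_j,g_j\rangle=\langle bf,g\rangle\qquad(b\in B).$$
Taking $b\in A$ shows that $g\perp[f]$. As $Tf\in[f]$, taking $b=\varphi$ gives
$$\sum_j\langle Tf_j,g_j\rangle=\langle Tf,g\rangle=0 .\qquad∎$$

In the following two corollaries, $\mathcal W$ is the weak-$*$ closure of a subnormal algebra $\mathcal S$ on $H$.

**Corollary 6.2.** *Every weak-$*$ closed subspace $\mathcal X\subseteq\mathcal W$ is reflexive. That is, if $T\in\mathcal B(H)$ and $Tf\in\overline{\mathcal Xf}$ for all $f\in H$, then $T\in\mathcal X$.*

*Proof.* Since $\overline{\mathcal Xf}\subseteq[f]$, Theorem 1.1 gives $T\in\mathcal W$. By Theorem 1.2, a weak-$*$ continuous functional on $\mathcal W$ that annihilates $\mathcal X$ has the form $W\mapsto\langle Wf,g\rangle$ with $g\perp\mathcal Xf$. It therefore annihilates $T$. ∎

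Davidson and Hamilton [DH] showed that property $(\mathbb A_1(1))$ yields a distance formula of Nevanlinna–Pick type. By Theorem 1.2, their formula holds for all subnormal algebras. We include the short argument.

**Corollary 6.3.** *Let $\mathcal J$ be a weak-$*$ closed ideal of $\mathcal W$. For $f\in H$, let $Q_f$ be the projection onto $[f]\ominus\overline{\mathcal Jf}$. Then*
$$\operatorname{dist}(W,\mathcal J)=\sup_{f\in H}\|Q_fWQ_f\|\qquad(W\in\mathcal W).$$

*Proof.* Elements of $\mathcal J$ map $[f]$ into $\overline{\mathcal Jf}$, so the supremum is at most the distance.

Conversely, let $\Lambda$ be a weak-$*$ continuous functional of norm at most $1$ that annihilates $\mathcal J$. Write $\Lambda(W)=\langle Wf,g\rangle$ with $\|f\|\,\|g\|\le1+\varepsilon$. After projecting $g$ onto $[f]$, we have $g=Q_fg$. Since $W$ preserves $\overline{\mathcal Jf}$, it follows that $\Lambda(W)=\langle Q_fWQ_ff,g\rangle$. Take the supremum over $\Lambda$ and let $\varepsilon\to0$. ∎

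## 7. Examples

The first example explains why the proof avoids point evaluations. The second shows two limits of the results.

**Example 7.1.** Theorem 1.1 applies to the coordinate multipliers on the closure of the polynomials in $L^2(\mu)$, for any finite compactly supported measure $\mu$ on $\mathbb C^d$. It also applies to their restrictions to invariant subspaces of any multiplicity.

For product Lebesgue measure on $\mathbb T\times[0,1]$, this closure is $H^2\otimes L^2[0,1]$. On every nonzero invariant subspace, the second coordinate acts as a self-adjoint operator without eigenvalues. Thus no such subspace carries a bounded point evaluation. The subspaces in Lemma 5.2 are nevertheless nontrivial: for $x=1$, $a=z_1$ and $|\lambda|<1$ they are infinite-dimensional. ∎

**Example 7.2.** The compression of the shift to $H^2\ominus z^2H^2$ is a $2\times2$ Jordan block. It generates a two-dimensional unital algebra, whereas its invariant subspaces are preserved by a three-dimensional algebra of triangular matrices. So Theorem 1.1 does not pass to compressions.

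Also, the zero operator on $\mathbb C^2$ is not a compression of the shift to a semi-invariant subspace. Indeed, by Beurling's theorem, $\dim(\mathcal M\ominus z\mathcal M)\le1$ for every invariant subspace $\mathcal M$. Without added multiplicity one can therefore realize individual functionals, but not in general whole representations as in [LMT]. ∎

## 8. Questions

The proof of Theorem 5.1 is qualitative, and it gives no estimate for the distance to $\mathcal W$.

**Question 8.1.** Is the weak-$*$ closure $\mathcal W$ of a subnormal algebra hyperreflexive? That is, is $\operatorname{dist}(T,\mathcal W)$ bounded by a constant times $\sup\|(I-Q)TQ\|$, where $Q$ runs over the projections onto invariant subspaces?

Theorems 3.1 and 4.1 treat one functional at a time.

**Question 8.2.** Given a sequence of weak-$*$ continuous functionals $\Lambda_i$ on $\mathcal W$, are there a single vector $f$ and vectors $g_i$ such that $\Lambda_i(W)=\langle Wf,g_i\rangle$ for all $i$ and all $W\in\mathcal W$?
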